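\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pn}{\partial_{\mathbf n}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the Cahn-Hilliard equation with logarithmic potential:\\
finite-time loss of strict separation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the Cahn-Hilliard equation with constant mobility and logarithmic potential in the unit ball of $\R^n$, subject to Neumann or kinetic rate dependent dynamic boundary conditions. Solutions stay away from the pure phases when $n\le2$, and the question has been open for $n\geq3$. We prove that the answer is negative for all sufficiently large $n$. At every temperature, there are smooth and strictly separated initial data for which the solution approaches a pure phase in finite time and the chemical potential becomes unbounded. The proof constructs a cascade. A near contact with the pure phase along a sphere emits a weak wave. The biharmonic flow focuses this wave into a near contact along a smaller sphere, where the chemical potential is larger. The three-dimensional case remains open.
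\end{abstract}

\tableofcontents

\section{Introduction}
The Cahn-Hilliard equation \cite{CH} models the demixing of two components. Its logarithmic free energy confines the phase function to $[-1,1]$, but does not by itself keep it at a positive distance from $\pm1$. Such a bound is called \emph{strict separation}. When it holds, the singular nonlinearity can be replaced by a smooth one, and higher regularity follows. For this reason it is the central regularity question for the model, under classical as well as dynamic boundary conditions.

\subsection{Model description}
Let $\Omega$ be the unit ball of $\R^n$ and $\Gamma=\partial\Omega$. We consider
\begin{equation}\label{CH}
\partial_t\varphi=\Delta\mu,\qquad \mu=-\Delta\varphi+F'(\varphi)\quad\text{in }\Omega\times(0,T),\qquad \varphi(0)=\varphi_0,
\end{equation}
where
\begin{equation}\label{log}
F(r)=\frac{\Theta}{2}\big[(1+r)\ln(1+r)+(1-r)\ln(1-r)\big]-\frac{\Theta_c}{2}r^2,\qquad \Theta>0,\quad\Theta_c\in\R .
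\end{equation}
On $\Gamma$ we impose either the Neumann conditions
\begin{equation}\label{N}
\pn\varphi=\pn\mu=0,
\end{equation}
or the dynamic boundary conditions for $\psi=\varphi|_\Gamma$,
\begin{equation}\label{D}
\partial_t\psi=\Delta_\Gamma\theta-\pn\mu,\qquad
\theta=\pn\varphi-\delta\Delta_\Gamma\psi+G'(\psi),\qquad L\pn\mu=\theta-\mu .
\end{equation}
Here $\delta>0$, the potential $G$ has the form \eqref{log} with its own coefficients, and $L\in[0,\infty]$. For $L=\infty$ the last condition means $\pn\mu=0$. The cases $L=0$, $L=\infty$ and $0<L<\infty$ are due to \cite{GMS}, \cite{LW} and \cite{KLLM}, respectively.

\subsection{A brief overview of related literature}
For \eqref{N} and $n=2$, Miranville and Zelik \cite{MZ04} proved that weak solutions are strictly separated for $t\ge t_0$, whatever $t_0>0$. Other proofs and wider classes of potentials are given in \cite{GGM,GGG,GP}. For $n=3$ this instantaneous separation is known for singularities stronger than \eqref{log}, see \cite{MZ04,LP}. For \eqref{log} itself, separation holds after a long time \cite{AW}. The problem for $n\geq3$ is recorded as open in \cite{CE}. It has a positive answer for the three-dimensional nonlocal equation \cite{Po}, which is of second order.

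For \eqref{D}, Lv and Wu \cite{LvW1} established well-posedness with non-smooth potentials and identified the limits in $\delta$ and $L$. Instantaneous separation in two dimensions and eventual separation in three were obtained in \cite{FW,LvW2}; see also \cite{KS}. When the boundary potential is regular, pure states can be reached on $\Gamma$ \cite{MZ10}. We are not aware of an example in the literature where a separated solution of \eqref{CH}--\eqref{log} loses separation inside a smooth domain.

\subsection{Goal of the paper}
We give such an example in every sufficiently large dimension. Write $X=(x,z)\in\R^d\times\R^3$ and $v=1-\varphi$. After rescaling, the basic configuration is
\begin{equation}\label{model}
v\approx(|x|^2-1)^2-8d^2t+M|z|^2,\qquad M\gg1 .
\end{equation}
At $t=0$ the right-hand side crosses zero on the sphere $\{|x|=1,\ z=0\}$. The proof has three parts.
\begin{itemize}
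\item[(1)] \emph{Emission.} The potential keeps $v$ positive. Since $M$ is large, it acts in a thin set, and its effect is that of an explicit source of size $M^{-1/2}$ (Proposition \ref{thin}).
\item[(2)] \emph{Focusing.} The biharmonic flow amplifies the emitted wave at the origin by a factor exponential in $d$. For suitable $M$ the wave recreates \eqref{model} at a scale about $d$ times smaller (Proposition \ref{repro}). It also increases the unscaled coefficient of $|z|^2$. This coefficient therefore grows geometrically, and stays ahead of the logarithm.
\item[(3)] \emph{Iteration.} One parameter in the initial datum suffices to repeat the step indefinitely within a finite time.
\end{itemize}
That higher order equations can lose regularity in large dimension goes back to Maz'ya \cite{Ma}; see also Davies \cite{Da}. Those examples rely on rough coefficients. Blow-up through a self-reproducing configuration is in the spirit of Tao \cite{Tao}. We also use the representation of the biharmonic semigroup by complex-time heat kernels (cf.\ \cite{Fu}), and capacity test functions of the kind introduced in \cite{CM}.

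\medskip
\textbf{Plan of the paper.} Section \ref{s2} contains the main theorem. Section \ref{s3} treats the linear focusing and Section \ref{s4} the emission. The cascade is built in Section \ref{s5}. The local theory is recalled in the Appendix.

\section{Main Results}\label{s2}
\subsection{Preliminaries}
Throughout, $n=d+3$ and $d$ is large. A function is \emph{symmetric} if it depends on $X$ only through $|x|$ and $|z|$. The constants $c,C>0$ are absolute, while $C_d$ may depend on $d$ and on the coefficients of the problem. The symbol $o(1)$ refers to $d\to\infty$ and is uniform in all other quantities. We write
\[
A\lesssim B\ \text{ if }\ A\le e^{o(d)}B,\qquad A\asymp B\ \text{ if }\ cB\le A\le CB .
\]
A solution of $\partial_tY+\Delta^2Y=0$ is called \emph{free}. On $\R^n$ we set
\[
\cR f(t)=-\int_{-\infty}^t\Delta e^{-(t-t')\Delta^2}f(t')\dd t',
\]
so that $u=\cR f$ solves $\partial_tu+\Delta^2u=-\Delta f$. By scaling,
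\begin{equation}\label{sup}
\|\cR f(t)\|_{L^\infty}\le C_d\int_{-\infty}^t(t-t')^{-1/2}\|f(t')\|_{L^\infty}\dd t' .
\end{equation}
We also use interior regularity. If $\partial_tv+\Delta^2v=-\Delta g(v)$ in a cylinder, and $v$ takes values in a compact interval where $g$ is smooth, then all derivatives of $v$ are bounded in smaller backward cylinders.

\subsection{Problem setting}
Fix $q>n+4$. A \emph{separated solution} on $[0,T]$ satisfies $|\varphi|<1$ on $\overline\Omega\times[0,T]$ and belongs to the parabolic Sobolev space $W^{4,1}_q(\Omega\times(0,T))$. In case \eqref{D} we also require $\psi\in W^{4,1}_q(\Gamma\times(0,T))$. The following standard facts are justified in the Appendix.

\begin{proposition}\label{local}
Let $\varphi_0\in C_c^\infty(\Omega)$ with $|\varphi_0|<1$.

(1) Problem \eqref{CH} with \eqref{N} or \eqref{D} has a unique maximal separated solution, defined on $[0,T_{\max})$. It is smooth in $\Omega$, inherits the rotational symmetries of $\varphi_0$, and depends continuously on $\varphi_0$ on compact time intervals. If $T_{\max}<\infty$, then $\sup_{t<T_{\max}}\|\varphi(t)\|_{L^\infty}=1$.

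(2) Suppose that $\varphi_0=0$ for $|X|\ge1/4$, and that $|\varphi|\le1/2$ for $|X|\ge1/4$ and $t\le\bar t\le1$. Then $|\varphi|\le C_d\bar t^{1/2}$ for $|X|\geq1/2$ and $t\le\bar t$.
\end{proposition}

\subsection{Statement of results}
\begin{theorem}[Loss of strict separation]\label{main}
There is $n_0$ with the following property. Let $n\ge n_0$, let $F$ be given by \eqref{log}, and impose \eqref{N}, or \eqref{D} with any $\delta>0$ and $L\in[0,\infty]$. For every $\varepsilon\in(0,1)$ there is $\varphi_0\in C_c^\infty(\{|X|<\varepsilon\})$ with $0\le\varphi_0<1$ such that $T_{\max}\le\varepsilon$ and
\[
\limsup_{t\uparrow T_{\max}}\ \max_{|X|\le\varepsilon}\varphi(X,t)=1,\qquad
\limsup_{t\uparrow T_{\max}}\ \max_{|X|\le\varepsilon}\mu(X,t)=+\infty .
\]
For any given $k<n/2$, the datum can be chosen with $\|\varphi_0\|_{H^k(\Omega)}\le\varepsilon$.
\end{theorem}

\begin{remark}
The dual norm estimate that gives uniqueness of weak solutions (cf.\ \cite[Theorem 2.2]{LvW1}) does not involve the dimension. Hence a weak solution with datum $\varphi_0$ agrees with $\varphi$ before $T_{\max}$, and instantaneous separation fails for it. The theorem includes $\Theta>\Theta_c$, where $F$ is strictly convex.
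\end{remark}

\begin{remark}
The number $n_0$ is absolute, but it is large and we do not estimate it. The theorem does not decide the case $n=3$. It shows that a proof of separation there must use the dimension.
\end{remark}

\section{Focusing by the biharmonic flow}\label{s3}
Put $\ell=d^{-1/3}$ and introduce the tubes
\[
\cT_k=\{X:\ (|x|-1)^2+|z|^2<k^2\ell^2\},\qquad \cZ_k=\cT_k\times\{t>-kd^{-3}/10\},\qquad k=1,\dots,7 .
\]
We use the measure $\dd m=\dd X/|\mathbb S^{d-1}|$. On functions radial in $x$ it equals $\rho^{d-1}\dd\rho\dd z$ with $\rho=|x|$, and $\rho^{\pm(d-1)}\lesssim1$ on $\cT_7$. Near the origin we use the variables
\[
S=d|x|^2/2,\qquad Z=d|z|^2/2 .
\]

\subsection{Kernel estimates}
For $f$ radial in $x$, write $\cR f(X,t)=\iint\cK(X,X',t-t')f(X',t')\dd m(X')\dd t'$, where $\cK$ depends on $x'$ through $\rho=|x'|$. The Gaussian identity
\[
\Lambda e^{-t\Lambda^2}=\frac{1}{i\sqrt{16\pi t^3}}\int_{\Re w=1}w\,e^{w^2/(4t)}e^{-w\Lambda}\dd w
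\]
gives
\begin{equation}\label{kernel}
\cK=\frac{1}{i\sqrt{16\pi t^3}}\int w\,e^{w^2/(4t)}h_w\dd w,\qquad
h_w=\frac{|\mathbb S^{d-1}|}{(4\pi w)^{n/2}}\,e^{-(|x|^2+\rho^2+|z-z'|^2)/(4w)}J\Big(\frac{\rho|x|}{2w}\Big).
\end{equation}
Here $J(\omega)$ is the average of $e^{\omega\vartheta_1}$ over $\vartheta\in\mathbb S^{d-1}$. That is, $J(\omega)=\Gamma(d/2)(\omega/2)^{-\nu}I_\nu(\omega)$ with $\nu=d/2-1$. Set $D^2=(|x|-\rho)^2+|z-z'|^2$. If $D>0$, the contour can be moved to any pair of conjugate rays from $0$ with argument in $(\pi/4,\pi/2)$. Since $J'(\omega)$ equals $\omega/d$ times the function $J$ of dimension $d+2$, differentiating \eqref{kernel} only raises $\nu$ by one or inserts polynomial factors.

\begin{lemma}\label{global}
Let $X'\in\cT_5$, $D\ge\ell$ and $0<t\le1$. Then $\cK$, and each of its derivatives of fixed order, is bounded in modulus by $e^{o(d)}N\exp(-c(D^4/t)^{1/3})$, where
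\[
N=e^{0.18d}\ \text{ for all }x,\qquad N=e^{0.16d}\ \text{ if }|x|\ge1/5,\qquad N=|x|^{-\nu}\ \text{ if }|x|\ge2 .
\]
\end{lemma}
\begin{proof}
Take the rays with $\cos(\arg w)=0.705$. Put $\omega=\rho|x|/(2w)$ and $|x|/\rho=e^{\pm\beta}$ with $\beta\ge0$. Define $\beta'$ by $\sinh\beta'=0.7\sinh\beta$. Then
\[
h_w=(2w)^{-1}(4\pi w)^{-3/2}(\rho|x|)^{-\nu}e^{-\omega\cosh\beta-|z-z'|^2/(4w)}I_\nu(\omega).
\]
In Schl\"afli's formula $I_\nu(\omega)=\frac1{2\pi i}\int_{\infty-i\pi}^{\infty+i\pi}e^{\omega\cosh\xi-\nu\xi}\dd\xi$ (see \cite{Wa}), place the vertical part of the path on $\Re\xi=\beta'$. There
\[
\Re(\omega\cosh\xi)\le\big((\Re\omega)^2+|\omega|^2\sinh^2\beta'\big)^{1/2}\le\Big(1+\frac{0.7}{0.705}(\cosh\beta-1)\Big)\Re\omega .
\]
The horizontal parts contribute at most $e^{-\nu\beta'}$. Hence
\[
|h_w|\le C|w|^{-5/2}(\rho|x|)^{-\nu}e^{-\nu\beta'}e^{-cD^2/|w|}.
\]
If $|x|\ge\rho$, then $(\rho|x|)^{-\nu}e^{-\nu\beta'}\lesssim|x|^{-\nu}$. If $|x|\le\rho$, this factor equals $\rho^{-2\nu}e^{\nu(\beta-\beta')}$. The difference $\beta-\beta'$ increases with $\beta$. It is less than $0.319$ at $\beta=\ln5$, and it tends to $\ln(10/7)<0.357$. Finally $|e^{w^2/(4t)}|\le e^{-c|w|^2/t}$ on the rays, and integration in $w$ gives the result.
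\end{proof}

For the precise behavior near the origin, put $w=1/(2d\zeta)$ and $t=\tau d^{-3}$. By Stirling's formula, for $z'=0$ we have
\begin{equation}\label{saddle}
\rho^{d-1}\cK=c_d\,\tau^{-3/2}\Im\int e^{d\Phi_\tau(\zeta)}\rho^{d-1}e^{-d\zeta(\rho^2-1+|X|^2)/2}J(d\rho|x|\zeta)\,\zeta^{-3/2}\dd\zeta .
\end{equation}
The integral is over one ray, $c_d$ is real with $|c_d|=e^{o(d)}$, and
\[
\Phi_\tau(\zeta)=\frac1{16\tau\zeta^2}+\frac12\ln\zeta+\frac{1-\zeta}2 .
\]
Saddle points satisfy $4\tau\zeta^2(1-\zeta)=1$. We fix
\[
\tau_*=\frac{16}{225},\qquad \zeta_*=\frac{9+i\sqrt{99}}8,\qquad\alpha=\arg\zeta_*,\qquad p=\zeta_*(1-\zeta_*)=\frac1{4\tau_*\zeta_*},\qquad\sigma=-p^2 .
\]
Then $\zeta_*$ is a saddle point of $\Phi_{\tau_*}$, and
\[
|\zeta_*|^2=\frac{45}{16},\qquad\cos^2\alpha=\frac9{20},\qquad p=|p|e^{-i\alpha},\qquad \sigma=\frac{|p|^2}{10}(1+i\sqrt{99}),\qquad\partial_\tau\Phi_{\tau_*}(\zeta_*)=\sigma .
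\]
The amplification exponent is
\[
\gamma=\Re\Phi_{\tau_*}(\zeta_*)=\frac14\ln\frac{45}{16}-\frac3{32}=0.1647\ldots
\]
We shall use the two inequalities $0.16<\gamma$ and $0.18<5\gamma/4$.

\begin{lemma}\label{core}
There is $A\in\mathbb C$, depending only on $d$, with $|A|=e^{(\gamma+o(1))d}$ and the following property. Let $z'=0$, $\rho=1+y/d$ with $|y|\le d\ell$, $|x|\le1/5$, and $t=\tau_*d^{-3}+sd^{-4}>0$ with $s\le1$. Then
\begin{equation}\label{dom}
|\rho^{d-1}\cK|\le C|A|e^{-c(|s|+S+Z)+C|y|}+e^{0.16d}.
\end{equation}
Uniformly for bounded $(S,Z,s,y)$,
\begin{equation}\label{lim}
\rho^{d-1}\cK=\Re\big(Ae^{\sigma s-pS-\zeta_*Z+(1-\zeta_*)y}\big)+o(|A|).
\end{equation}
For bounded $S$, both statements extend to derivatives in $(S,Z,s)$.
\end{lemma}
\begin{proof}
Integrate in \eqref{saddle} along $\zeta=ke^{i\alpha}$, $k>0$, and put $\xi=\Re\zeta$. On this ray
\[
\Re\Phi_\tau=-\frac1{160\tau k^2}+\frac12\ln k+\frac12-\frac\xi2 .
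\]
This is increasing in $\tau$ and strictly concave in $k$. For $\tau=\tau_*$ it is maximal at $k=|\zeta_*|\in(1,5/2)$.

The integral definition of $J$ gives $|J(\omega)|\le\min\{e^{|\Re\omega|},e^{(\Re\omega)^2/(2d)}\}$. Moreover $J(\omega)=\prod_l(1+\omega^2/j_l^2)$, where the positive Bessel zeros satisfy $\sum j_l^{-2}=1/(2d)$ and $\sum j_l^{-4}=1/(2d^2(d+2))$, see \cite{Wa}. Therefore $|J(\omega)|\le e^{|\omega|^4/(4d^3)}$ when $\Re\omega^2\le0$, as is the case on our ray. Also $J(\omega)=(1+o(1))e^{\omega^2/(2d)}$ for $\omega=O(\sqrt d)$.

Let $k\ge5/2$, so that $\xi\ge5/3$. The first bound on $J$ shows that the logarithm of the integrand, divided by $d$, is at most
\[
0.7+\frac12\ln\xi-\frac\xi2+\min\Big\{\frac{\xi(\xi-1)}{50},\frac\xi5\Big\}+o(1)\,\xi-\frac1{160\tau k^2}.
\]
The sum of the first four terms is at most $0.15-\xi/1000$. Indeed, with the first entry of the minimum it is less than $0.145$ at $\xi=5/3$ and has slope below $-0.07$ up to $\xi=10$. For $\xi\geq10$ we use the second entry. The last term absorbs negative powers of $\tau$. So this range contributes $\lesssim e^{0.15d}$.

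For $k\le5/2$ we have $\rho^4|x|^2k^3\le\cos\alpha$. The quartic bound on $J$ then gives
\[
\big|\rho^{d-1}e^{-d\zeta(\rho^2-1+|X|^2)/2}J(d\rho|x|\zeta)\big|\le e^{C|y|-d\xi|X|^2/4}.
\]
For $k\le1$ we have $\Re\Phi_\tau\le0.15-1/(320\tau k^2)$, so this range also contributes $\lesssim e^{0.15d}$. For $1\le k\le5/2$ we have $\tau^{-3/2}|e^{d\Phi_\tau}|\le Ce^{-c|s|}|e^{d\Phi_{\tau_*}}|$. Laplace's method at the nondegenerate saddle now gives \eqref{dom} and \eqref{lim}, with $|A|\asymp|c_d|d^{-1/2}e^{\gamma d}$. Derivatives in $(S,Z,s)$ insert only powers of $\zeta^{\pm1}$ and $1/\tau$, and raise the index of $J$. They are estimated in the same way.
\end{proof}

\subsection{The emitted wave}
Put $a=|x|^2$, $b=|z|^2$ and $T=d^2t$. We say that $\partial_a^i\partial_b^j\partial_T^k$ has \emph{weight} $i+j+2k$.

\begin{definition}
An \emph{$M$-background} is a symmetric free solution $Y$ on $\{|X|\le2,\ |t|\le d^{-3}\}$ such that $R=Y-Mb$ has the following properties. At $(a,b,T)=(1,0,0)$ we have $R=R_a=0$ and $R_{aa}=2$. The derivatives of $R$ of weight at most $2$ are bounded by $d^{1/4}$. Those of weight $3$ and $4$ are bounded by $d^{-1/2}$.
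\end{definition}

Since $\Delta=2d\partial_a+4a\partial_a^2+6\partial_b+4b\partial_b^2$, the free equation gives $R_T=-4R_{aa}+o(1)=-8+o(1)$. Hence $P(x,t)=Y(x,0,t)$ satisfies
\begin{equation}\label{P}
P=(1+o(1))(|x|^2-1)^2-(8+o(1))d^2t,\qquad \big|Y-P-M|z|^2\big|\le d^{1/4}|z|^2 .
\end{equation}
With $P_-=\max\{-P,0\}$ we define
\[
\kappa=M^{-1/2},\qquad c_0=8\pi\,3^{-3/2},\qquad f^Y=c_0\kappa P_-^{3/2}\,\delta_{z=0},\qquad W=\cR f^Y .
\]
We also set $c_*=ie^{i\alpha}/\sin\alpha$.

\begin{lemma}\label{wave}
There are $\kappa_*=e^{-(\gamma+o(1))d}$ and $t_*=\tau_*d^{-3}+O(d^{-4})$, depending only on $d$, with the following property. If $\kappa=\kappa_*e^\lambda$, $|\lambda|\le1$, and $s:=d^4(t-t_*)\le1$, then
\begin{align}
|W|&\le e^{-cd}&&\text{for }|x|\ge1/5,\ X\notin\cT_6,\label{Wa}\\
|W|&\le Ce^{-c(|s|+S+Z)}+e^{-cd}&&\text{for }|x|\le1/5,\label{Wb}\\
W&=e^\lambda\Re\big(c_*e^{\sigma s-pS-\zeta_*Z}\big)+o(1)&&\text{for bounded }(S,Z,s).\label{Wc}
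\end{align}
The last relation also holds for derivatives in $(S,Z,s)$.
\end{lemma}
\begin{proof}
In the variables $\rho=1+y/d$ and $t'=s'd^{-4}$,
\[
W=c_0\kappa d^{-8}\iint\rho^{d-1}\cK\,(d^2P)_-^{3/2}\dd y\dd s' .
\]
By \eqref{P}, the integrand is supported in $\{s'\geq0,\ |y|\le2\sqrt{s'}\}$. There $(d^2P)_-\le9s'$, and $d^2P\to4y^2-8s'$ locally uniformly. We apply Lemma \ref{core} and dominated convergence. The relevant limit integral is
\[
I=\iint e^{-\sigma s'+(1-\zeta_*)y}(8s'-4y^2)_+^{3/2}\dd y\dd s'
=8^{3/2}\,\Gamma(5/2)\sqrt{2\pi}\,\sigma^{-3}e^{(1-\zeta_*)^2/(2\sigma)}\ne0 .
\]
Choose $s_*\in[-2\pi/\Im\sigma,0]$ and $\kappa_*>0$ such that $c_0\kappa_*d^{-8}AIe^{\sigma s_*}=c_*$, and put $t_*=\tau_*d^{-3}+s_*d^{-4}$. Then \eqref{lim} gives \eqref{Wc}, and \eqref{dom} gives \eqref{Wb}. Lemma \ref{global} gives \eqref{Wa}, because $0.16<\gamma$.
\end{proof}

\subsection{Reproduction of the background}
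For a small absolute constant $\lambda_0>0$, fixed in the next proof, put
\[
M_*=\kappa_*^{-2},\qquad M_\pm=M_*e^{\pm2\lambda_0},\qquad \mathcal I=[M_-,M_+] .
\]

\begin{proposition}\label{repro}
Let $Y$ be an $M$-background with $M\in\mathcal I$. Let $Y^+$ be a symmetric free solution on $\{S,Z,|s|\le1\}$ such that $Y^+=Y+W+O(e^{-cd})$ there, together with the derivatives of weight at most $4$. There is $M^+\in(0,\infty]$, depending continuously on $Y^+$, such that
\begin{equation}\label{cover}
M^+=\infty\ \text{ if }M=M_+,\qquad M^+<M_-\ \text{ if }M=M_- .
\end{equation}
Whenever $M^+\in\mathcal I$, there are numbers
\[
r\asymp d^{-1},\qquad B\asymp d^{-2},\qquad t^+=t_*+o(d^{-4}),
\]
also depending continuously on $Y^+$, for which the following hold.

(1) The function $B^{-1}Y^+(rX,t^++r^4t)$ is an $M^+$-background.

(2) $M^+B/r^2\ge M+d$.

(3) Let $|X|\le2$ and $|x|\le1/5$. Then $Y+W\ge cd^{-3}$ for $t\le t^+-r^4d^{-3}$. If $|X|\ge2r$, this bound holds for $t\le t^++r^4d^{-3}$.
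\end{proposition}
\begin{proof}
Write $M=M_*e^{-2\lambda}$ with $|\lambda|\le\lambda_0$. The definition of a background and \eqref{Wc} give, with derivatives in $(S,Z,s)$,
\[
Y^+-M|z|^2=V_\lambda+o(1),\qquad V_\lambda=1+e^\lambda\Re\big(c_*e^{\sigma s-pS-\zeta_*Z}\big).
\]
At $\lambda=S=Z=s=0$ we compute
\begin{equation}\label{jet}
V=V_S=0,\qquad V_{SS}=-V_s=|p|^2,\qquad V_Z=2\Re\zeta_*=9/4 .
\end{equation}

\emph{Step 1: $V_0>0$ on $\{Z=0,\ S\ge0,\ s\le0\}$, except at the origin.} On this quadrant $V_0$ is a harmonic function of $\sigma s-pS$ and tends to $1$ at infinity. So it suffices to check the two edges. On $s=0$, with $y=|p|S\sin\alpha>0$,
\[
V_0=1-e^{-y\cot\alpha}(\cos y+\cot\alpha\sin y)>0 .
\]
On $S=0$, with $y=-s\Im\sigma>0$,
\[
V_0=1-e^{-y/\sqrt{99}}\,\frac{\sin(\alpha-y)}{\sin\alpha}.
\]
For $y\le3\pi/2$ we have $\sin(\alpha-y)\le\sin\alpha$. For $y\ge3\pi/2$ we have $e^{-y/\sqrt{99}}<0.63<\sin\alpha$. Thus $V_0>0$ on this edge too.

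\emph{Step 2: the new zero.} By \eqref{jet} we can choose a small rectangle $Q=[0,S_1]\times[-s_1,s_1]$, and then $\lambda_0$, so that the zero set of $Y^+|_{Z=0}$ in $Q$ is the graph of a uniformly convex function $s(S)$. Let $S^+$ be its minimizer and $s^+=s(S^+)$. These depend continuously on $Y^+$.

For $V_\lambda$, extended to $S<0$, the minimizer solves $\lambda+\sigma s-pS=0$. This gives $S=c_1\lambda$ and $s=-c_2\lambda$ with $c_1,c_2>0$. Consequently
\[
S^+=c_1\max\{\lambda,0\}+o(1),
\]
and $S^+=0$ when $\lambda=-\lambda_0$. For $S^+>0$ define
\[
r^2=\frac{2S^+}d,\qquad B=\frac12(S^+)^2\,\partial_S^2Y^+,\qquad t^+=t_*+s^+d^{-4},\qquad M^+=\frac{r^2}B\,\partial_bY^+ ,
\]
with the derivatives taken at $(S^+,0,s^+)$. For $S^+=0$ put $M^+=\infty$. By \eqref{jet},
\[
\partial_bY^+=M+\big(9/8+O(\lambda_0)+o(1)\big)d .
\]
For small $\lambda_0$ this proves (2). It also shows that $M^+\asymp M/(dS^+)$, which yields the continuity of $M^+$ and \eqref{cover}.

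Suppose that $M^+\in\mathcal I$. Then $S^+\asymp1/d$, and hence $\lambda$ and $s^+$ are $o(1)$. The new variables are given by $S=S^+a$, $Z=S^+b$ and $s-s^+=4(S^+)^2T$. So the derivatives of weight $j\ge2$ of the new remainder $R$ are $O(d^{2-j})$. By construction $R=R_a=R_b=0$ and $R_{aa}=2$ at $(1,0,0)$. This proves (1).

\emph{Step 3: positivity.} If $|z|^2\ge d^{-3}$, the term $M|z|^2$ dominates. So we may assume $Z=o(1)$. For $(S,s)\notin Q$ we have $Y+W\ge c$, by Step 1, \eqref{P} and \eqref{Wb}. For $(S,s)\in Q$,
\[
Y^+\ge c(S-S^+)^2+c(s^+-s)_+-C(s-s^+)_++M|z|^2/2 .
\]
A time interval of length $r^4d^{-3}$ has length $dr^4\asymp d^{-3}$ in the variable $s$. Moreover, $|X|\ge2r$ implies $S\ge2S^+$ or $|z|\ge r$. This proves (3).
\end{proof}

\section{The source generated by a thin contact}\label{s4}
Let $\chi$ be a product of smooth cutoffs in space and in time, symmetric, with $0\le\chi\le1$. We take it equal to $1$ on $\cZ_3$, supported in $\cZ_4$, and with derivatives bounded by powers of $d$. In this section all integrals and norms are taken with respect to $\dd m$. We write $\|\cdot\|$ for the $L^2$ norm and $\|h\|_{-1}=\|(-\Delta)^{-1/2}h\|$. Hardy's inequality gives $\|h\|_{L^2(|X|<2)}\le C\|\nabla h\|$. By duality, $\|h\|_{-1}\le C\|h\|$ if $h$ is supported in $\{|X|\leq2\}$.

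\begin{proposition}\label{thin}
Let $Y$ be an $M$-background with $M\in\mathcal I$, let $\bar t\le d^{-3}$, and put $\epsilon=e^{-3d}$. Let $v$ and $g$ be smooth, with $v$ symmetric, and set $f=\chi g(v)$ and $u=\cR f$. Assume the following on $\cZ_5\cap\{t\le\bar t\}$.
\begin{itemize}
\item[(i)] $0<v\le e^d$, and $v\ge d^{-4}$ outside $\cZ_1$.
\item[(ii)] $-\epsilon\le g(v)\le\epsilon(1+1/v)$ and $g'(v)\le\epsilon$.
\item[(iii)] $v=u+\widetilde Y$, where $\widetilde Y-Y$ and its derivatives of order at most $2$ in $(X,t)$ are bounded by $e^{-d}$.
\end{itemize}
Then, with time integrals taken up to $\bar t$,
\begin{align}
&\iint|f|\lesssim\kappa,\qquad \Big|\iint(f-f^Y)H\Big|\lesssim\kappa^{5/4}\|H\|_{C^1(\cZ_5)}\quad\text{for all }H\in C^1(\overline{\cZ_5}),\label{source}\\
&-\kappa^{1/9}\le u\lesssim1\quad\text{in }\cT_6 .\label{point}
\end{align}
\end{proposition}
\begin{proof}
Note that $\epsilon e^d\le e^{-d}\le\kappa^4$. For every test function $h$ we have
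\begin{equation}\label{weak}
(\partial_tu,h)_{-1}+(\nabla u,\nabla h)=\int fh .
\end{equation}

\emph{Step 1: an explicit approximation.} Define $\varrho(x,t)\ge0$ by $3M\varrho^2=P_-$. Let
\[
u^\sharp=\begin{cases}P_--M|z|^2,&|z|\le\varrho,\\ 2M\varrho^3/|z|,&|z|\ge\varrho,\end{cases}
\]
multiplied by a smooth cutoff from $|z|\le\ell$ to $|z|\le2\ell$. Put
\[
f^\sharp=6M\mathbf 1_{\{|z|\le\varrho\}},\qquad v^\sharp=P+M|z|^2+u^\sharp .
\]
On $\cT_5$ we then have
\[
v^\sharp\ge\max\{0,M|z|^2-1\},\qquad f^\sharp v^\sharp=0,\qquad \int f^\sharp\dd z=c_0\kappa P_-^{3/2}.
\]
Before the cutoff, $-\Delta_zu^\sharp=f^\sharp$ and $\partial u^\sharp/\partial P_-=\min\{1,\varrho/|z|\}$. Since $\varrho\le\kappa$, it follows that
\[
\|\partial_tu^\sharp\|+\|\nabla_xu^\sharp\|+\|\Delta_zu^\sharp+f^\sharp\|\lesssim\kappa,\qquad\|\nabla u^\sharp\|\lesssim\kappa^{1/2}.
\]
So $e=u-u^\sharp$ vanishes initially and satisfies
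\begin{equation}\label{err}
\Big|(\partial_te,h)_{-1}+(\nabla e,\nabla h)-\int(f-f^\sharp)h\Big|\lesssim\kappa\big(\|h\|_{-1}+\|\nabla h\|\big).
\end{equation}

\emph{Step 2: the energy estimate.} By (iii) and \eqref{P}, we have $e=v-v^\sharp+e_1$ on $\cZ_5$, with $|e_1|\lesssim\kappa^2(1+v^\sharp)$. Using $fv\le\epsilon(1+v)$, $f\ge-\epsilon$ and $f^\sharp v\ge0$, we obtain
\[
\int(f-f^\sharp)e+\frac12\int f_+v^\sharp\le e^{o(d)}\kappa^2\Big(1+\int f_+\Big).
\]
Testing \eqref{weak} with a spatial cutoff equal to $1$ on $\cT_4$ gives
\[
\iint f_+\lesssim1+\sup_t\|e\|_{-1}+\Big(\int\|\nabla e\|^2\dd t\Big)^{1/2}.
\]
Now take $h=e$ in \eqref{err} and apply Young's inequality. We find
\begin{equation}\label{energy}
\sup_t\|e\|_{-1}^2+\int\|\nabla e\|^2\dd t+\iint f_+v^\sharp\lesssim\kappa^2 .
\end{equation}

\emph{Step 3: proof of \eqref{source}.} Let $\eta$ be a cutoff supported in $\cT_5\cap\{|z|\le2\kappa^{1/2}\}$ and equal to $1$ on $\cT_4\cap\{|z|\le\kappa^{1/2}\}$. Since $z\in\R^3$, we may arrange that
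\[
\|\nabla(\eta H)\|+\|\partial_t(\eta H)\|\lesssim\kappa^{1/4}\|H\|_{C^1}.
\]
Take $h=\eta H$ in \eqref{err} and integrate by parts in time. By \eqref{energy},
\[
\Big|\iint(f-f^\sharp)\eta H\Big|\lesssim\kappa^{5/4}\|H\|_{C^1}.
\]
Where $|z|\ge\kappa^{1/2}$ we have $v^\sharp\ge1/(2\kappa)$, so \eqref{energy} gives $\iint|f|(1-\eta)\lesssim\kappa^3$. Replacing $f^\sharp$ by $f^Y$ costs $\lesssim\kappa^2\|H\|_{C^1}$. This proves the second estimate in \eqref{source}. The first follows with $H=1$, because $f\geq-\epsilon$.

\emph{Step 4: proof of \eqref{point}.} Let $\tilde\chi$ be a spatial cutoff equal to $1$ on $\cT_4$ and supported in $\cT_5$. Differentiate \eqref{weak} in time and test with $h=\partial_tu+\tilde\chi\partial_t\widetilde Y$, which equals $\partial_tv$ on the support of $\chi$. By (i) and (ii),
\[
h\,\partial_tf\le\epsilon\chi h^2+2\epsilon d^4|h\,\partial_t\chi| .
\]
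The functions $\partial_t\widetilde Y$, $\partial_t^2\widetilde Y$ and $\nabla\partial_t\widetilde Y$ are $\lesssim1$. Therefore
\[
\sup_t\|\partial_tu\|_{-1}^2+\int\|\nabla\partial_tu\|^2\dd t\lesssim1 .
\]
Since $\int\|\nabla u\|^2\dd t\lesssim\kappa$, this also gives $\sup_t\|\nabla u\|\lesssim\kappa^{1/4}$.

Fix a time and put $\tilde\mu=(-\Delta)^{-1}\partial_tu$. Then $\|\nabla\tilde\mu\|\lesssim1$ and $\Delta u=\tilde\mu-f\le\tilde\mu+\epsilon$. Regard $\tilde u=\rho^{(d-1)/2}u$ as a function of $(\rho,z)\in\R^4$, and let $\Delta_4$ be the Laplacian of $\R^4$. We have
\[
\Delta_4\tilde u=\rho^{(d-1)/2}\Delta u+\frac{(d-1)(d-3)}{4\rho^2}\,\tilde u .
\]
The four-dimensional Sobolev inequality on $\cT_7$ gives $\|\tilde u\|_{L^4}\lesssim\kappa^{1/4}$, and $\Delta_4\tilde u\le k$ for some $k\geq0$ with $\|k\|_{L^4}\lesssim1$. The mean value inequality on balls of radius $r'<\ell$ yields
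\[
-\tilde u\le C\big(\|\tilde u\|_{L^4}/r'+r'\|k\|_{L^4}\big)\quad\text{in }\cT_6 .
\]
Taking $r'=\kappa^{1/8}$ proves the lower bound.

On $\{u>2\}\cap\operatorname{supp}\chi$ we have $v\ge1$, so $f\le2\epsilon$. Kato's inequality gives $\Delta(u-2)_+\ge-|\tilde\mu|-2\epsilon$. The same mean value argument, with $r'=\ell/2$, proves the upper bound.
\end{proof}

By Lemma \ref{global} we may take $H$ in \eqref{source} to be the kernel $\cK$ or one of its derivatives. Since $0.18<5\gamma/4$, we obtain
\begin{equation}\label{uW}
u=W+O(e^{-cd})\quad\text{outside }\cT_6,\text{ together with derivatives of fixed order.}
\end{equation}
The same holds at later times $t\leq d^{-3}$ for the responses to $f\mathbf 1_{\{t\le\bar t\}}$ and $f^Y\mathbf 1_{\{t\le\bar t\}}$.

\section{The cascade}\label{s5}
The dimension is now fixed and large. We choose a large number $\Lambda$ and then a small number $r_0$, both depending on $d$ and on the coefficients.

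\subsection{Initial data and generations}
For $M_0\in\mathcal I$, the polynomial
\[
Y_0=(|x|^2-1)^2-8d(d+2)t+M_0|z|^2
\]
is an $M_0$-background. Let $\eta_0$ be a radial cutoff from $\{|X|\le1\}$ to $\{|X|\le2\}$. Put $B_0=\Lambda^{-5}$ and
\begin{equation}\label{data}
\varphi_0(X)=\eta_0\Big(\frac X{\Lambda r_0}\Big)\Big(1-B_0Y_0\Big(\frac X{r_0},-d^{-3}\Big)\Big).
\end{equation}
For large $\Lambda$ we have $0\le\varphi_0<1$ and $B_0e^d\le1$. The number $M_0$ is our only free parameter.

Let $\eta$ be a radial cutoff from $\{|X|\le1/2\}$ to $\{|X|\le3/4\}$, and set $v=1-\eta\varphi$ on $\R^n$. Then
\begin{equation}\label{veq}
\partial_tv+\Delta^2v=-\Delta\big(\eta F'(\varphi)+f_{\rm c}\big),
\end{equation}
where $f_{\rm c}$ is the Newtonian potential of the commutator terms. As long as $|\varphi|\le1/2$ for $|X|\ge1/4$, interior regularity bounds $f_{\rm c}$ and its derivatives by $C_d$.

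A \emph{generation} $j$ consists of numbers $t_j,r_j,B_j$ and $M_j\in\mathcal I$. Working \emph{in $j$-units} means replacing $v$ by $B_j^{-1}v(r_jX,t_j+r_j^4t)$. We put $t_0=r_0^4d^{-3}$ and $\hat t_0=0$, and define
\[
t_j^-=t_j-r_j^4d^{-3},\qquad \hat t_{j+1}=t_j+r_j^4(t_*-d^{-7/2}),\qquad m_j=B_j/r_j^2 .
\]
In $j$-units the nonlinearity becomes $g_j(v)=m_j^{-1}F'(1-B_jv)$.

For $j\ge1$, let $Y_j$ be the free evolution of $v(\hat t_j)$, written in $j$-units. Generation $j+1$ will be obtained by applying Proposition \ref{repro} in $j$-units, with $Y=Y_j$ and with $Y^+$ the free evolution of $v(\hat t_{j+1})$. That is,
\[
r_{j+1}=rr_j,\qquad B_{j+1}=BB_j,\qquad t_{j+1}=t_j+r_j^4t^+,\qquad M_{j+1}=M^+ .
\]
Then $Y_{j+1}$ is an $M_{j+1}$-background, and $m_{j+1}M_{j+1}\ge m_jM_j(1+d/M_+)$. Hence $m_j$ grows geometrically, and
\begin{equation}\label{small}
\frac{1+j+|\ln B_j|}{m_j}\le C_dr_0^2\qquad\text{for all }j .
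\end{equation}
Moreover $t_j^-<\hat t_{j+1}<t_{j+1}^-$. In $j$-units, all times belonging to later generations satisfy $s=d^4(t-t_*)=o(1)$.

The free evolution of $v(0)$ is not exactly $Y_0$, but the difference is harmless. In $0$-units it is $O(e^{-c\Lambda})$ on $\{|X|\le\Lambda/2\}$ for $|t|\le d^{-3}$, with derivatives. On $\{|X|\ge\Lambda/2\}$, the unscaled datum $v(0)$ is at least $c\Lambda^{-3}$, and its free evolution changes it by at most $C_d\Lambda^{-4}$. Thus, for large $\Lambda$, this free evolution lies in $[B_0/2,5/4]$ on $\{|X|\ge2r_0\}$.

Let $\chi_j$ be the cutoff $\chi$ placed in generation $j$. Set $f_j=\chi_jF'(\varphi)$ and $U_j=\cR f_j$. We call the rest of the source in \eqref{veq} the \emph{regular source}. Let $W_j$ be the wave associated with $Y_j$.

\subsection{Uniform estimates}
Suppose that generations $0,\dots,N$ are defined. Let $\bar t\in[t_N^-,\hat t_{N+1}]$, or let $\bar t\in[t_N^-,t_{N+1}^-]$ if generation $N+1$ is defined too. We say that the solution is \emph{controlled up to} $\bar t<T_{\max}$ if the following three conditions hold.
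\begin{itemize}
\item[\textbf{(C1)}] For each $j\le N$, in $j$-units and between the times $t_j^-$ and $\bar t$, we have $\iint|f_j|\dd m\dd t\le1$, and $v\le e^d$ on $\{|X|\le2\}$.
\item[\textbf{(C2)}] In the same units and time range, $v\ge d^{-4}$ on $\{|X|\le2\}\setminus\cZ_1$. If $j<N$, we exclude the ball $\{|X|<2r_{j+1}/r_j\}$ after the time $t_{j+1}^-$.
\item[\textbf{(C3)}] In the original units, $B_0/4\le v\le3/2$ for $|X|\ge2r_0$, and $|\varphi|\le1/2$ for $|X|\ge1/4$.
\end{itemize}

\begin{lemma}\label{boot}
Let $r_0$ be small, independently of $N$, and let the solution be controlled up to $\bar t$. Then the inequalities in {\rm(C1)--(C3)} are strict. If $\bar t\ge\hat t_{N+1}$, the hypotheses of Proposition \ref{repro} hold in generation $N$. If $\bar t=t_{N+1}^-$, the conditions {\rm(C1)} and {\rm(C2)} for generation $N+1$ hold strictly at that time.
\end{lemma}
\begin{proof}
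Fix $j\le N$ and work in $j$-units, unless stated otherwise. After the time $\hat t_j$, the function $v$ is the sum of $Y_j$ and the responses to all sources acting after $\hat t_j$. We estimate these in turn.

\emph{The regular source.} By (C2) and (C3), its unscaled size is at most $C_d(i+1)$ up to the time $t_{i+1}^-$. Summing \eqref{sup} over $i\ge j-1$ and using \eqref{small}, we see that its response is at most $C_d(j+1)/m_j\le C_dr_0^2$. On $\cZ_7\setminus\cZ_1$ we have $d^{-4}\le v\le e^d$. So $v$ has bounded derivatives on $\cZ_6\setminus\cZ_2$, and the regular source has derivatives bounded by $C_dr_0^2$ on $\cZ_6$. By interior estimates, its response has such derivatives on $\cZ_5$. For small $r_0$ all these bounds are below $e^{-2d}$.

\emph{Older generations.} Let $i<j$. In $i$-units, the ball $\{|X|\le2r_j/r_i\}$ is at distance at least $1/2$ from $\cT_4$. The time elapsed since $\hat t_j$ is at most $2d^{-7/2}(r_{j-1}/r_i)^4$. By (C1) and Lemma \ref{global}, the part of $f_i$ acting after $\hat t_j$ contributes, in $j$-units and with derivatives, at most
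\[
\frac{B_i}{B_j}\,e^{0.19d}\exp\big(-cd^{7/6}(r_i/r_{j-1})^{4/3}\big).
\]
Since $B_i/B_j\le(Cd^2)^{j-i}$ and $r_i/r_{j-1}\ge(cd)^{j-1-i}$, the sum over $i<j$ is below $e^{-2d}$.

Consequently, after the time $t_j^-$,
\begin{equation}\label{dec}
v=Y_j+U_j+\sum_{j<i\le N}U_i+O(e^{-2d})\quad\text{on }\{|X|\le2\},
\end{equation}
and on $\cZ_5$ the error is equally small with derivatives.

\emph{Younger generations.} Let $i>j$. Points of the tube $\cT_5$ of generation $j$ satisfy $|x|\ge r_j/(2r_i)$ in $i$-units. By (C1) and Lemma \ref{global}, $U_i$ and its derivatives of order at most $2$ are $\lesssim(r_j/r_i)^8(2r_i/r_j)^\nu$ there. The sum over $i>j$ is below $e^{-2d}$.

We have now verified hypothesis (iii) of Proposition \ref{thin}. Hypothesis (i) follows from (C1) and (C2). Hypothesis (ii) follows from \eqref{log}, \eqref{small} and $0<B_jv\le1$. Hence \eqref{source}, \eqref{point} and \eqref{uW} hold in every generation. In particular $\iint|f_j|<1$. By \eqref{Wa} and \eqref{Wb}, we also have $|U_i|\le e^{-cd}B_i$ for $|X|\ge2r_i$ in the original units. So outside the ball excluded in (C2), the relation \eqref{dec} reduces to
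\[
v=Y_j+U_j+O(e^{-cd}).
\]

\emph{Improvement of the bounds.} Outside the excluded ball the last relation gives $v\lesssim M_+$, hence $v<e^d$. Inside that ball, $v\le e^dB_{j+1}/B_j<e^d$.

For $|x|\ge1/5$ and outside $\cZ_1$, we have $Y_j\ge c/d$ by \eqref{P}. There $U_j\ge-e^{-cd}$, by \eqref{point}, \eqref{uW} and \eqref{Wa}. For $|x|\le1/5$ we have $v=Y_j+W_j+O(e^{-cd})$. Up to the time $\hat t_{j+1}$, that is, for $s\le-\sqrt d$, this is at least $1/2$ by \eqref{Wb}. At later times it is at least $cd^{-3}$, by Proposition \ref{repro}(3). So (C2) is strict.

For (C3), write $v$ as the free evolution of $v(0)$, plus $\sum_iU_i$, plus the response to the regular source. On $\{|X|\ge2r_0\}$ the last two terms are at most $B_0/10$. This improves the bounds on $v$. For small $r_0$, it also gives $|\varphi|\le1/4$ on $\{1/4\le|X|\le1/2\}$. For $|X|\ge1/2$ we use Proposition \ref{local}(2), since $\bar t\le2r_0^4$.

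\emph{The next generation.} Suppose that $\bar t\geq\hat t_{N+1}$, and work in $N$-units on $\{S,Z,|s|\le1\}$. The difference $Y^+-Y_N$ is the response to the sources acting between $\hat t_N$ and $\hat t_{N+1}$, up to the negligible initial error when $N=0$. The older generations contribute at most $e^{-2d}$, as above. The regular source contributes at most $C_dr_0^2$, also with derivatives, because it was switched off at least $d^{-4}$ earlier. By \eqref{uW}, the source $f_N$ may be replaced by $f^{Y_N}$. By Lemma \ref{global}, the part of $f^{Y_N}$ acting after $\hat t_{N+1}$ contributes $O(e^{-cd^{7/6}})$. Therefore $Y^+=Y_N+W_N+O(e^{-cd})$ with derivatives, as Proposition \ref{repro} requires.

Finally, at the time $t_{N+1}^-$ and in $(N+1)$-units, these relations give $v=Y_{N+1}+O(e^{-cd})$ on $\{|X|\le2\}$. By \eqref{P}, we have $7/d\le Y_{N+1}\le5M_+$ there. This proves the last assertion.
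\end{proof}

\subsection{Passage through all generations}
\textbf{Proof of Theorem \ref{main}.} We construct nested compact intervals $\mathcal I=I_0\supset I_1\supset\cdots$ of parameters $M_0$, with the following properties.
\begin{itemize}
\item On $I_N$, the generations $0,\dots,N$ are defined and depend continuously on $M_0$.
\item For $M_0\in I_N$, the solution is controlled up to $t_N^-<T_{\max}$.
\item The map $M_0\mapsto M_N$ sends $I_N$ onto $\mathcal I$.
\end{itemize}
For $N=0$ these hold by \eqref{data}.

Assume them for some $N$. By Lemma \ref{boot} and continuity in time, the solution remains controlled up to $\hat t_{N+1}$, as long as it exists. If $T_{\max}\le\hat t_{N+1}$ for some parameter in $I_N$, we stop and keep that parameter. Otherwise $Y^+$ depends continuously on $M_0\in I_N$, by Proposition \ref{local}(1), and Proposition \ref{repro} applies. By \eqref{cover}, the continuous function $M^+$ takes both the value $\infty$ and a value below $M_-$ on $I_N$. So it maps some compact subinterval $I_{N+1}$ onto $\mathcal I$. This defines generation $N+1$. By Lemma \ref{boot}, the solution remains controlled up to $t_{N+1}^-$, as long as it exists. If $T_{\max}\le t_{N+1}^-$ for some parameter in $I_{N+1}$, we stop and keep it. Otherwise the induction step is complete.

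If the construction never stops, take $M_0\in\bigcap_NI_N$. The times $t_N^-$ increase to a limit $T_\infty\le2r_0^4$. By (C1),
\[
1-\varphi(0,t_N^-)\le e^dB_N\to0 .
\]
Hence $T_{\max}=T_\infty$.

In every case we have found a datum with $T_{\max}\le2r_0^4$ whose solution is controlled on $[0,T_{\max})$. By (C1) and (C3), $\varphi\ge-1/2$ everywhere, and $\varphi\le1-B_0/4$ for $|X|\ge2r_0$. Proposition \ref{local}(1) now gives
\[
\limsup_{t\uparrow T_{\max}}\ \max_{|X|\le2r_0}\varphi(X,t)=1 .
\]
At an interior maximum point of $\varphi(t)$ we have $\mu\ge F'(\varphi)$. So $\mu$ is unbounded above in the same ball. Finally, \eqref{data} shows that $\varphi_0$ is supported in $\{|X|\le2\Lambda r_0\}$ and that $\|\varphi_0\|_{H^k}\le C(d,\Lambda,k)\,r_0^{n/2-k}$. Taking $r_0$ small completes the proof. \hfill$\square$

\appendix
\section{Appendix}
\textbf{Proof of Proposition \ref{local}.} We use the maximal $L^q$-regularity of parabolic boundary value problems that satisfy the Lopatinskii-Shapiro condition \cite{So,DHP}. It states that the $W^{4,1}_q$ norm of the solution is bounded by the $L^q$ norm of the right-hand side and the trace norms of compatible data. It applies to $\partial_t+\delta\Delta_\Gamma^2$ on $\Gamma$. It also applies to $\partial_t+\Delta^2$ in $\Omega$ with any of the boundary operators
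\[
(\pn\varphi,\ \pn\Delta\varphi),\qquad(\varphi,\ \pn\Delta\varphi),\qquad(\varphi,\ \Delta\varphi).
\]
The first pair covers \eqref{N}. In case \eqref{D}, write the surface equation as
\[
\partial_t\psi+\delta\Delta_\Gamma^2\psi=\Delta_\Gamma\big(\pn\varphi+G'(\psi)\big)-\pn\mu .
\]
The bulk boundary conditions are $\varphi=\psi$ together with
\[
\pn\Delta\varphi=\pn F'(\varphi)-L^{-1}(\theta-\mu)\quad\text{if }L>0,\qquad \Delta\varphi=F'(\varphi)-\theta\quad\text{if }L=0 .
\]
Every right-hand side here is of strictly lower order than $(\varphi,\psi)\in W^{4,1}_q\times W^{4,1}_q$, in the norm in which it is needed. As long as $|\varphi|$ stays below a constant less than $1$, the Gagliardo-Nirenberg inequality shows that the nonlinear terms grow at most linearly in these lower order norms. They can therefore be absorbed by interpolation.

The compatibility conditions hold because $\varphi_0$ vanishes near $\Gamma$ and $F'(0)=G'(0)=0$. The contraction principle then gives local existence, uniqueness and continuous dependence, and the a priori bound gives the continuation criterion. Uniqueness implies that symmetries are preserved. This proves (1).

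For (2), multiply $\varphi$ by a cutoff that equals $1$ for $|X|\ge1/2$ and vanishes for $|X|\le1/3$. The commutator terms are bounded by interior regularity, and the initial datum of the product is zero. The same estimate bounds the product in $W^{4,1}_q$ by $C_d$. Since $q>n+4$, this space embeds into the functions that are $1/2$-H\"older continuous in time, and (2) follows. \hfill$\square$

\end{document}
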